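\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathbf K}
\newcommand{\bS}{\mathbf S}
\newcommand{\bB}{\mathbb B}
\newcommand{\tr}{\operatorname{tr}}

\title{Sharp Rates for Bayesian Manifold Regression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Gaussian process regression with predictors on an unknown $d$-dimensional manifold in $\R^D$ and a regression function of unknown H\"older smoothness $s>0$. For the squared exponential kernel, we show that one fixed prior on the inverse bandwidth, for example an exponential law, gives the posterior rate $(\log n/n)^{s/(2s+d)}$ for all $s$, all $d$ and all designs. The dimension need not be known or estimated, and the likelihood is not tempered. We prove that no fixed bandwidth prior does better. This confirms, for regression, a conjecture of van der Vaart and van Zanten that a logarithmic factor is necessary, and determines its power. We then show that a hierarchical Mat\'ern prior attains the exact minimax rate $n^{-s/(2s+d)}$ for all $s$ and $d$, on any set whose covering numbers are of order $r^{-d}$. For regular random designs, these rates hold in integrated loss without truncation of the posterior.
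\end{abstract}

\section{Introduction}

High-dimensional predictors often have few degrees of freedom, and a regression method should benefit from this without being told about it. We work with the model
\begin{equation}\label{model}
Y_i=f_0(X_i)+\sigma Z_i,\qquad Z_i\overset{iid}{\sim}N(0,1),\qquad i=1,\dots,n,
\end{equation}
where $\sigma>0$ is known and the $X_i$ lie in an unknown compact set $\M\subset\R^D$ of dimension $d$.

Yang and Dunson \cite{YD} gave $f$ a squared exponential Gaussian process (GP) prior in the ambient coordinates, with an inverse bandwidth $A$ such that $A^d$ is Gamma distributed. For a $C^\gamma$ manifold and H\"older smoothness $s\le\min(2,\gamma-1)$, they obtained the contraction rate $n^{-s/(2s+d)}(\log n)^{d+1}$. Their bound deteriorates polynomially if $d$ is misspecified, so they estimate it or select it by cross validation. The closest later work is that of Tang, Wu, Cheng and Dunson \cite{TWCD}, who treat all $s>0$ on smooth manifolds, as well as sets of low Minkowski dimension. They adapt to $d$ through a bandwidth prior computed from nearest neighbour statistics of the data, and the power of their logarithmic factor still grows with the dimension. Both papers truncate the posterior when the design is random.

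The correct logarithmic factor is in question even on the cube $[0,1]^d$. There van der Vaart and van Zanten \cite{VZ} obtained the power $(4s+d)/(4s+2d)$ and conjectured that some logarithm is necessary. Castillo, Kerkyacharian and Picard \cite{CKP} found the rate $(\log n/n)^{s/(2s+d)}$, with a lower bound in white noise, for a different prior built from the heat kernel of a known space and tuned to its dimension. Mat\'ern priors are known to avoid logarithms on Euclidean domains \cite{FB,SHV}, and on smooth manifolds when their regularity matches that of $f_0$ and exceeds $d/2$ \cite{RBTR}.

In this article we determine the exact rate of the prior of \cite{YD}, and show that the bandwidth prior need not involve $d$ at all. We also give a Mat\'ern prior that is exactly minimax, adaptively in $s$, $d$ and $\M$.

The dimension enters earlier priors through the sieve condition of the testing approach. That condition can be avoided by tempering the likelihood \cite{BPY}. We keep the ordinary posterior and study the marginal likelihood directly, as was done in \cite{SVZ,SV} for models with a known eigenbasis. The difficulty is that the marginal likelihood is insensitive to small eigenvalues of the kernel matrix, although these contribute to the posterior spread. Our main tool is an inequality, valid for every finite configuration of points, which shows that the small eigenvalues never dominate.

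Section 2 states the results for the squared exponential kernel, and Section 3 those for the Mat\'ern kernel. Section 4 collects the auxiliary results, which are proved in Section 5. The main theorems are derived in the appendix.

\section{Squared Exponential Processes on Manifolds}

\subsection{Background}

The prior considered in this section is
\begin{equation}\label{prior}
f\mid A=a\sim GP(0,K_a),\qquad K_a(x,y)=e^{-a^2|x-y|^2},\qquad A\sim\rho,
\end{equation}
where $\rho$ is a probability measure on $(0,\infty)$ that depends neither on $n$ nor on the data $S_n=\{(X_i,Y_i)\}_{i\le n}$. We write $\Pi(\cdot\mid S_n)$ for the posterior, $\hat f$ for its mean, and $\|g\|_n^2=n^{-1}\sum_ig(X_i)^2$. If the $X_i$ are drawn independently from a law $G$, we also write $\|g\|_2^2=\int g^2\,dG$.

Let $\F_s(R)$ be the ball of radius $R$ in the H\"older space $C^s(\R^D)$. Only the values of $f_0$ on $\M$ matter. If $\M$ is a compact $C^\gamma$ submanifold and $s\le\gamma$, then every intrinsically defined $f_0\in C^s(\M)$ is the restriction of an element of some $\F_s(R)$. To see this, write $\M$ locally as a graph, extend $f_0$ to be constant in the transverse coordinates, and use a partition of unity.

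Constants $c,C>0$ may change from line to line. They may depend on $\M,D,d,s,R,\sigma$, the prior and the constants in the assumptions. They do not depend on $n$, the design or $f_0\in\F_s(R)$. All assertions involving rates are for $n\ge n_0$, where $n_0$ has the same dependence.

\subsection{Assumptions on the predictors}

Let $\bB(x,r)$ denote the Euclidean ball. Each result uses one or two of the following conditions.
\begin{itemize}
\item[(M1)] For an integer $1\le d\le D$ and some $\alpha\in(0,1]$, the set $\M$ is contained in finitely many sets which, after a rigid motion, have the form $\{(u,\phi(u)):|u|\le1\}$. Here $\phi:\R^d\to\R^{D-d}$ has a bounded and $\alpha$-H\"older derivative.
\item[(M2)] For a real $d>0$ and all $r\le1$, the set $\M$ is covered by $Cr^{-d}$ balls of radius $r$.
\item[(G)] The law $G$ on $\M$ satisfies $cr^d\le G(\bB(x,r))\le Cr^d$ for all $x\in\M$ and $r\le1$.
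\end{itemize}
Condition (M1) holds for compact $C^\gamma$ submanifolds with any $\gamma>1$, with or without boundary, and for their finite unions. It implies (M2). Condition (G) holds on such a manifold if $G$ has a density bounded above and below with respect to volume.

\subsection{Rate under fixed design}

Throughout this section, $\epsilon_n=(\log n/n)^{s/(2s+d)}$. We ask only that the tail of $\rho$ is not too light:
\begin{equation}\label{tail}
\rho([a,2a])\ge\exp\{-Ca^d(\log a)^{1+d/2}\}\quad\text{for all large }a.
\end{equation}
Exponential, Gamma, lognormal and half-Cauchy laws satisfy \eqref{tail} for every $d\ge1$.

\begin{theorem}\label{T1}
Assume (M1) and \eqref{tail}, and let $s,R>0$. For all $X_1,\dots,X_n\in\M$ and $f_0\in\F_s(R)$, with probability at least $1-C/n$,
\[
\int\|f-f_0\|_n^2\,d\Pi(f\mid S_n)\le C\epsilon_n^2 .
\]
The same holds for the plug-in posterior at any $\hat a$ whose marginal likelihood is at least half of the supremum over $a>0$.
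\end{theorem}

By Markov's inequality the posterior contracts at rate $\epsilon_n$, and by Jensen's inequality $\|\hat f-f_0\|_n\le C\epsilon_n$. The theorem covers $A^{d'}\sim Ga(a_0,b_0)$ for every $0<d'\le d$. Hence the polynomial loss in the bound of \cite[Corollary 2.2]{YD} for $d'<d$ does not actually occur.

\subsection{Rate under random design}

\begin{theorem}\label{T2}
Under the conditions of Theorem \ref{T1}, let the $X_i$ be drawn independently from a law $G$ on $\M$. Each of the following holds with probability at least $1-C/n$.
\begin{enumerate}
\item For arbitrary $G$, $\ \int\|\,|f-f_0|\wedge1\,\|_2^2\,d\Pi(f\mid S_n)\le C\epsilon_n^2$.
\item Under (G), $\ \int\|f-f_0\|_2^2\,d\Pi(f\mid S_n)\le C\epsilon_n^2$.
\end{enumerate}
\end{theorem}

The first part gives the rate $\epsilon_n$ for the posterior truncated at any fixed level $M\ge R$, which is the object studied in \cite{YD,TWCD}. The second part needs neither truncation nor the restriction $s>d/2$. We do not know whether it holds without (G).

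\subsection{A matching lower bound}

\begin{theorem}\label{T3}
Assume (M1), let the $X_i$ be drawn independently from a law satisfying (G), and let $s,R>0$. Let $\rho$ be any probability measure on $(0,\infty)$. There exist $c>0$ and $f_n\in\F_s(R)$ such that, when $f_0=f_n$,
\[
\Pi(\|f-f_n\|\le c\epsilon_n\mid S_n)\to0\ \text{ in probability},\qquad P(\|\hat f-f_n\|\le c\epsilon_n)\to0 .
\]
Here $\|\cdot\|$ is either $\|\cdot\|_n$ or $\|\cdot\|_2$.
\end{theorem}

Thus $\epsilon_n$ is the exact worst-case rate of \eqref{prior} under \eqref{tail}. The proof uses the design only through the counts \eqref{counts}, so it also applies to a regular grid in $[0,1]^d$. The case $\M=[0,1]^d$ confirms the conjecture of \cite{VZ} for regression, in the sense of rates uniform over a H\"older ball.

\section{Adaptation without a Logarithmic Factor}

By Theorem \ref{T3}, no fixed choice of $\rho$ removes the logarithm, so we change the kernel. The Mat\'ern kernel with regularity $\nu$ and inverse bandwidth $a$ is
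\begin{equation}\label{matern}
K_{\nu,a}(x,y)=E\exp\{-a^2|x-y|^2/(4\gamma_\nu)\},\qquad\gamma_\nu\sim Ga(\nu,1).
\end{equation}
It increases in $\nu$ and decreases in $a$, and $K_{1/2,a}(x,y)=e^{-a|x-y|}$. We give $f$ the prior $GP(0,K_{\nu,a})$, with one of two hyperpriors.
\begin{itemize}
\item[(H1)] The regularity $\nu\ge1/2$ is fixed, and $a\sim\rho$, where $\rho([a,2a])\ge ca^{-q}$ for some $q$ and all $a\ge1$.
\item[(H2)] $(\nu,a)=(\frac12+\max(\theta,0),\,1+\max(-\theta,0))$, where $\theta\sim\rho$ has a density on $\R$ that is at least $c(1+|\theta|)^{-q}$ for some $q$. The Cauchy law is an example.
\end{itemize}

\begin{theorem}\label{T4}
Assume (M2). Let $0<s\le\nu$ under (H1), and let $s>0$ be arbitrary under (H2). Then the bounds for $\Pi(\cdot\mid S_n)$ in Theorem \ref{T1} and in both parts of Theorem \ref{T2} hold with
\[
\epsilon_n=n^{-s/(2s+d)} .
\]
\end{theorem}

This rate is minimax already when $\M$ is a known $d$-dimensional cube \cite{Stone}. Under (H2), a single prior attains it for every smoothness, every real dimension and every set satisfying (M2).

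\section{Auxiliary Results}

\subsection{The marginal likelihood}

For a positive semidefinite matrix $\K$ with eigenvalues $\lambda_i$, put
\[
L(\K)=\sum_i\log(1+\lambda_i),\quad T(\K)=\sum_i\frac{\lambda_i}{1+\lambda_i},\quad T_2(\K)=\sum_i\Big(\frac{\lambda_i}{1+\lambda_i}\Big)^2 .
\]
We use four elementary facts.
\begin{itemize}
\item[(F1)] $L-T\ge T_2/2$ and $L(\K)=\int_0^1T(u\K)\,du/u$. Also $T(u\K)\ge uT(\K)-u^2T_2(\K)$ for $u\ge1$. These hold eigenvalue by eigenvalue.
\item[(F2)] By the min-max principle, $L$, $T$ and $T_2$ are monotone in the positive semidefinite order $\preceq$. They do not increase when $\K$ is replaced by a principal submatrix, or by $M\K M^*$ with $\|M\|\le1$.
\item[(F3)] $T$ is subadditive, since $T(\K_1+\K_2)=\sum_j\tr\K_j(I+\K_1+\K_2)^{-1}$. For a partition of the indices, with coordinate projections $P_l$ and diagonal blocks $\K_{ll}$, we have $\K=\sum_l\K^{1/2}P_l\K^{1/2}$. The $l$th term has the same nonzero eigenvalues as $\K_{ll}$, so $T(\K)\le\sum_lT(\K_{ll})$.
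\item[(F4)] Suppose that $\sigma^2\K$ is the covariance of $W'+W''$, where both vectors are centered and $W'$ lies in a fixed linear space $V$. Then $T(u\K)\le\dim V+2u\sigma^{-2}E|W''|^2$, by (F2) and (F3).
\end{itemize}

For a kernel $K_\theta$, let $\K_\theta=\sigma^{-2}(K_\theta(X_i,X_j))_{i,j}$, and write $L(\theta)$ and $T(\theta)$ for $L(\K_\theta)$ and $T(\K_\theta)$. Let $\|\cdot\|_\theta$ be the norm of its reproducing kernel Hilbert space (RKHS) on $\R^D$. With $\mathbf f=(f_0(X_i)/\sigma)_i$, define
\begin{align*}
B(\theta)&=\mathbf f^T(I+\K_\theta)^{-1}\mathbf f=\min_h\{\sigma^{-2}n\|h-f_0\|_n^2+\|h\|_\theta^2\},\\
\kappa(\theta)&=L(\theta)-T(\theta)+B(\theta).
\end{align*}
Let $\Lambda_\theta$ be the marginal likelihood of $\theta$ divided by the likelihood of $f_0$, and let $\hat f_\theta$ be the posterior mean given $\theta$.

We call a family of kernels indexed by an interval \emph{ordered} if $K_\theta\ge0$, $K_\theta(x,x)=1$, and the maps $\theta\mapsto K_\theta(x,y)$ are either all nondecreasing or all nonincreasing. The families in \eqref{prior}, (H1) and (H2) are ordered.

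\begin{lemma}\label{Lml}
Let the family be ordered, let the design be fixed, and let $\|f_0\|_\infty\le R$. Suppose that $\Psi\ge\log n$ and $\rho(\kappa\le\Psi)\ge e^{-\Psi}$. With probability at least $1-C/n$, for all $\theta$,
\begin{gather}
|2\log\Lambda_\theta+\kappa(\theta)|\le\kappa(\theta)/2+C\log n,\label{ml1}\\
\sigma^{-2}n\|\hat f_\theta-f_0\|_n^2+\|\hat f_\theta\|_\theta^2\le T(\theta)+C(\kappa(\theta)+\log n)\le C'n,\label{ml2}\\
\int\Lambda_\theta\,d\rho(\theta)\ge e^{-C\Psi},\qquad\rho(\kappa>C\Psi\mid S_n)\le n^{-3}.\label{ml3}
\end{gather}
The constants depend only on $R$ and $\sigma$.
\end{lemma}

\subsection{Posterior spread}

Given $\theta$, the posterior variances at the design points sum to $\sigma^2T(\theta)$. Lemma \ref{Lml} controls only $L-T$, which can be much smaller for a general matrix. For instance, $\K=n^{-1/2}I$ has $T\asymp\sqrt n$ and $L-T\asymp1$. The next two lemmas exclude this for our kernels. In both, the design is an arbitrary finite family in $\R^D$, $a>0$ is arbitrary, and $N$ is the size of any $1/a$-separated subset of the design.

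\begin{lemma}\label{Lse}
For the kernel $K_a$ we have $cN\le L\le C(L-T)$, with constants depending only on $D$ and $\sigma$.
\end{lemma}

\begin{lemma}\label{Lma}
For the kernel $K_{\nu,a}$ with $1/2\le\nu\le\bar\nu$ we have $cN\le L\le C(L-T)$, with constants depending only on $D$, $\sigma$ and $\bar\nu$.
\end{lemma}

\subsection{Decentering and the log determinant}

Approximation error $a^{-s}$ with squared RKHS norm $a^d$ was obtained for $s\le2$ in \cite{YD}, and for all $s$ on smooth manifolds in \cite{TWCD}; see \cite{LSY} for Besov classes. Ambient extensions are used for a similar purpose in \cite{HS}. The sharp rate requires a logarithmic gain in the error.

\begin{lemma}\label{Lapp}
Assume (M1) and let $f_0\in\F_s(R)$. For all large $a$ there is a function $h$ with
\[
\sup_\M|h-f_0|\le C(a\sqrt{\log a})^{-s},\qquad\|h\|_a^2\le Ca^d .
\]
\end{lemma}

The next lemma replaces the usual small ball estimate. Its order agrees with that found in \cite{CKP} for the heat kernel.

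\begin{lemma}\label{Lrank}
Assume (M1), fix $\eta>0$, and let $\bar a\ge n^\eta$. There is a linear space $V$ of bounded Borel functions on $\M$, with $\dim V\le C(\bar a\sqrt{\log n})^d$, with the following property. For every $a\le\bar a$, a process $W\sim GP(0,K_a)$ can be written as a sum $W'+W''$ of centered processes, where $W'\in V$ and $\sup_{x\in\M}EW''(x)^2\le n^{-4}$. Moreover, for every design in $\M$ and every $a\le\bar a$,
\[
L(a)\le C(\bar a\sqrt{\log n})^d\log n .
\]
\end{lemma}

For the Mat\'ern kernel, the corresponding bounds contain no logarithm.

\begin{lemma}\label{Lmat}
Assume (M2). Let $1/2\le\nu\le\bar\nu$, $a\ge1$ and $b=(na^{2\nu})^{1/(2\nu+d)}$. The following hold with constants that may depend on $\bar\nu$.
\begin{enumerate}
\item $L(\nu',a)\le Cb^d$ for every design in $\M$ and every $\nu'\in[\nu,\infty)$.
\item If $s\le\nu$, $a\le b$ and $f_0\in\F_s(R)$, there is a function $h$ with $\sup_\M|h-f_0|\le Cb^{-s}$ and $\|h\|_{\nu,a}^2\le C(a^d+nb^{-2s})$.
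\end{enumerate}
\end{lemma}

\subsection{Empirical and integrated norms}

Rosa \cite{Rosa} used matrix concentration to avoid truncation for Sobolev-type and series priors. We need a version that is uniform in the kernel.

\begin{lemma}\label{Lnorm}
Let the $X_i$ be drawn independently from a law satisfying (G). Let $0<\eta<1/(2d)$ and $\bar a=n^{1/d-2\eta}$. Consider an ordered family with $1-K_\theta(x,y)\le\bar a|x-y|$. With probability at least $1-C/n$, for all $\theta$ and all $g$ in the RKHS of $K_\theta$,
\[
\|g\|_2^2\le C(\|g\|_n^2+\|g\|_\theta^2/n).
\]
\end{lemma}

\section{Proofs}

We first fix some notation. Our kernels have the form $\int e^{i\langle\xi,x-y\rangle}\mu(\xi)\,d\xi$, with spectral densities
\[
\mu_a(\xi)=\frac{e^{-|\xi|^2/(4a^2)}}{(4\pi a^2)^{D/2}},\qquad
\mu_{\nu,a}(\xi)=\frac{\Gamma(\nu+D/2)}{\pi^{D/2}\Gamma(\nu)}\,\frac{a^{2\nu}}{(a^2+|\xi|^2)^{\nu+D/2}} .
\]
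If $h(x)=\int e^{i\langle\xi,x\rangle}F(\xi)\,d\xi$, then its squared RKHS norm is $\int|F|^2/\mu$. We call the support of $F$ the spectrum of $h$.

The GP can be realized as $W(x)=\mathcal W(e^{i\langle\cdot,x\rangle})$, where $\mathcal W$ is a real-linear isometry from the complex space $L_2(\mu)$ into a space of centered real Gaussian variables. We write $e_m(t)=\sum_{j<m}(it)^j/j!$, so that $|e^{it}-e_m(t)|\le|t|^m/m!$.

Finally, $\psi$ is a real Schwartz function whose Fourier transform equals one on $\bB(0,1)$ and vanishes outside $\bB(0,2)$. Put $\psi_t=t^D\psi(t\,\cdot)$. All moments of $\psi$ of positive order vanish, so Taylor's formula gives $\|\psi_t*f_0-f_0\|_\infty\le Ct^{-s}$.

\subsection{Proof of Lemma \ref{Lml}}

Put $\bS=\K_\theta(I+\K_\theta)^{-1}$ and $y=\mathbf f+Z$. The Gaussian formulas give
\begin{align*}
-2\log\Lambda_\theta&=L+y^T(I-\bS)y-|Z|^2\\
&=\kappa-(Z^T\bS Z-T)+2\mathbf f^T(I-\bS)Z .
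\end{align*}
The left side of \eqref{ml2} equals
\[
|\bS y-\mathbf f|^2+y^T\bS(I-\bS)y=B+Z^T\bS Z .
\]
Fix $\theta$ and $x>0$. By \cite[Lemma 1]{LM} and the Gaussian tail bound, with probability at least $1-4e^{-x}$,
\[
|Z^T\bS Z-T|\le2\sqrt{T_2x}+2x,\qquad|\mathbf f^T(I-\bS)Z|\le\sqrt{2Bx}.
\]
Since $T_2\le2\kappa$ and $B\le\kappa$, the left side of \eqref{ml1} is then at most $4\sqrt{2\kappa x}+2x\le\kappa/2+18x$. With $x=8\log n$, this gives \eqref{ml1} and \eqref{ml2} at this $\theta$. The last bound in \eqref{ml2} holds because $T\le L\le n/\sigma^2$ and $B\le nR^2/\sigma^2$.

The sum $\sum_{i,j}K_\theta(X_i,X_j)$ lies in $[0,n^2]$, and all its terms move in the same direction as $\theta$ varies. Hence there are at most $n^6+1$ representative values of $\theta$ such that every $\K_\theta$ is within $\sigma^{-2}n^{-4}$ of a representative in the entrywise $\ell_1$ norm. That norm dominates the trace norm, for which $L$, $T$ and $\bS$ are $1$-Lipschitz functions of $\K$. Outside an event of probability $e^{-n}$ we have $|Z|^2\le5n$, and then passing to a representative changes each quantity above by at most $C$. A union bound proves \eqref{ml1} and \eqref{ml2} for all $\theta$.

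Integrating $\Lambda_\theta$ over $\{\kappa\le\Psi\}$ and using \eqref{ml1} gives the first part of \eqref{ml3}. On $\{\kappa>C_1\Psi\}$ we have $\Lambda_\theta\le e^{-C_1\Psi/4+C\log n}$, which gives the second part when $C_1$ is large. \qed

\subsection{Proof of Lemma \ref{Lse}}

On a $1/a$-separated set the kernel matrix has bounded row sums, and hence bounded eigenvalues. For this submatrix, $T_2\ge c\tr\K^2\ge cN$. By (F2), the whole design satisfies
\begin{equation}\label{sep}
L\ge T_2\ge cN .
\end{equation}
By (F1), it remains to prove $T\le CT_2$.

After rescaling the points we may take $a^2=1/2$, so that $\mu$ is the standard normal density. Let $\mathbb H$ be the complex RKHS, with norm $\|\cdot\|$. Put $z_j=e^{ix_j}$ and $z^m=e^{i\langle m,x\rangle}$ for $m\in\Z^D$. The idea is that a function vanishing near the design points can be divided by multipliers that are small on the design.

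\emph{Step 1 (Division on a lattice).} We construct bounded linear operators $J_0,\dots,J_D$ on $\mathbb H$ such that $J_0f$ has spectrum in $\mathcal I=[-\frac12,\frac12]^D$ and
\begin{equation}\label{div}
f=J_0f+\sum_{j=1}^D(z_j-1)J_jf .
\end{equation}
By density we may assume that $f=\int e^{i\langle\xi,\cdot\rangle}F(\xi)\,d\xi$ has compact spectrum. Write $f=\sum_mz^mf_m$, where $f_m=\int_{\mathcal I}e^{i\langle\xi,\cdot\rangle}F(\xi+m)\,d\xi$. The numbers $\alpha_m=\|z^mf_m\|$ satisfy $\sum_m\alpha_m^2=\|f\|^2$.

Let $k\in\Z^D$ lie coordinatewise between $0$ and $m$, and put $p=m-k$. For $\xi\in\mathcal I$ we have $|\xi+m|^2-|\xi+k|^2\ge\sum_j|p_j|(|p_j|-1)$. Therefore
\[
\|z^kf_m\|\le\omega(m-k)\alpha_m,\qquad\omega(p)=\exp\Big\{-\frac14\sum_j|p_j|(|p_j|-1)\Big\},
\]
and $\omega$ is summable over $\Z^D$. Telescoping along a fixed monotone lattice path from $0$ to $m$ gives
\[
z^m-1=\sum_j(z_j-1)\sum_k\varepsilon_{jkm}z^k,
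\]
where $\varepsilon_{jkm}\in\{0,\pm1\}$ vanishes unless $k$ lies between $0$ and $m$. Set $J_0f=\sum_mf_m$ and $J_jf=\sum_{k,m}\varepsilon_{jkm}z^kf_m$. Then \eqref{div} holds, and $\|J_0f\|\le\sum_m\omega(m)\alpha_m\le C\|f\|$. Terms with different $k$ are orthogonal, so Young's inequality gives
\[
\|J_jf\|^2\le\sum_k\Big(\sum_m\omega(m-k)\alpha_m\Big)^2\le C\|f\|^2 .
\]

By \eqref{div}, $J_0f=f$ on $2\pi\Z^D$. The values of $J_0f$ on this lattice are the Fourier coefficients of its transform on $\mathcal I$. Hence $J_0f=0$ whenever $f$ vanishes on the whole lattice.

\emph{Step 2 (Division on a subset of the lattice).} Fix a Schwartz function $\chi$ with compact spectrum that equals one at the origin and zero at the other points of $2\pi\Z^D$. One can take the product of $\prod_j\sin(x_j/2)/(x_j/2)$ with any Schwartz function of compact spectrum that equals one at the origin. For a finite set $\mathcal P\subset2\pi\Z^D$, let $\chi_{\mathcal P}=\sum_{p\in\mathcal P}\chi(\cdot-p)$. This function is bounded and Lipschitz, uniformly in $\mathcal P$.

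Let $f\in\mathbb H$ vanish on $\mathcal P$, and put $g=\chi_{\mathcal P}J_0f$. The spectrum of $g$ lies in a fixed compact set, and $\|g\|_{L_2(\R^D)}\le C\|f\|$. Hence $\|g\|\le C\|f\|$. Also $g$ vanishes on the whole lattice, so $J_0g=0$. Applying \eqref{div} to $f$ and to $g$, we obtain
\begin{equation}\label{div2}
f=(1-\chi_{\mathcal P})J_0f+\sum_{j=1}^D(z_j-1)J_j(f+g)=:\sum_{j=0}^Dm_j\tilde J_jf .
\end{equation}
Here the $\tilde J_j$ are linear operators of norm at most $C$. The multipliers $m_0=1-\chi_{\mathcal P}$ and $m_j=z_j-1$ are $C$-Lipschitz and vanish on $\mathcal P$.

\emph{Step 3 (Designs close to the lattice).} Suppose that every design point is within $\delta\le1$ of $2\pi\Z^D$, and let $\mathcal P$ be the set of lattice points that occur in this way. By \eqref{sep}, $|\mathcal P|\le CT_2(\K)$.

Let $\mathcal Ef=(f(X_i)/\sigma)_i$, so that $\K=\mathcal E\mathcal E^*$. Let $P$ be the orthogonal projection onto the functions in $\mathbb H$ that vanish on $\mathcal P$. The matrix $\mathcal E(I-P)\mathcal E^*$ has rank at most $|\mathcal P|$. By \eqref{div2}, $\mathcal EP=\sum_jM_j\mathcal E\tilde J_jP$, where the $M_j$ are diagonal matrices of norm at most $C\delta$. The Cauchy--Schwarz inequality gives $\mathcal EP\mathcal E^*\preceq C\sum_jM_j\K M_j^*$. By (F2) and (F3),
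\[
T(u\K)\le|\mathcal P|+(D+1)\,T(C_1\delta^2u\K),
\]
where $C_1$ depends only on $D$. Take $u=D+2$, and fix $\delta$ so that $C_1\delta^2u\le1$. Then (F1) gives
\[
(D+2)T-(D+2)^2T_2\le|\mathcal P|+(D+1)T,
\]
and so $T\le CT_2$.

\emph{Step 4 (Arbitrary designs).} Partition the torus $\R^D/2\pi\Z^D$ into boundedly many sets of diameter at most $\delta$, and split the design accordingly. After a translation, Step 3 applies to each diagonal block $\K_{ll}$. By (F3) and (F2),
\[
T(\K)\le\sum_lT(\K_{ll})\le C\sum_lT_2(\K_{ll})\le CT_2(\K).
\]
This completes the proof. \qed

\subsection{Proof of Lemma \ref{Lma}}

\emph{Step 1 (Two local estimates).} Let $m=\lceil\bar\nu+D/2\rceil+1$. By Plancherel's theorem, for $t\ge a$,
\begin{equation}\label{sob}
\|g\|_{\nu,a}^2\le Ca^{-2\nu}t^{2\nu+D}\sum_{|k|\le m}t^{-2|k|}\|\partial^kg\|_{L_2(\R^D)}^2 .
\end{equation}

Next let $\nu'\ge\nu$ and $W\sim GP(0,K_{\nu',a})$. By \eqref{matern}, $\mu_{\nu',a}$ is the law of $a(2\gamma_{\nu'})^{-1/2}$ times an independent standard normal vector. Hence
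\[
\mu_{\nu',a}(|\xi|>t)\le\mu_{\nu,a}(|\xi|>t)\le C(a/t)^{2\nu}.
\]
On a set of diameter at most $\ell$ containing $x_0$, replace $e^{i\langle\xi,x\rangle}$ by
\[
e^{i\langle\xi,x_0\rangle}e_m(\langle\xi,x-x_0\rangle)\,1\{|\xi|\ell\le1\}.
\]
The error is at most $\min\{1,(|\xi|\ell)^m\}$. Applying $\mathcal W$, we obtain a random polynomial $W'$ of degree less than $m$ such that, on this set,
\begin{equation}\label{loc}
E(W(x)-W'(x))^2\le C\int_0^12mv^{2m-1}(a\ell/v)^{2\nu}\,dv\le C(a\ell)^{2\nu}.
\end{equation}

\emph{Step 2 (Upper bound).} We use an adaptive partition in the manner of Birman and Solomyak \cite{BS}. Consider the nested grids of half-open cubes of side $2^{-j}/a$, for $j\ge0$. Call a cube of level $j$ \emph{heavy} if it contains at least $n_j=4^{j\nu}$ design points. Let $H$ be the total number of heavy cubes. Every occupied cube of level $0$ is heavy, so $H\ge cN$.

The parent of a heavy cube is heavy. Hence the non-heavy children of heavy cubes are disjoint and cover the design, and there are at most $2^DH$ of them. Divide each into $p^D$ congruent cubes and apply \eqref{loc} on each of these. A non-heavy cube of level $j$ contains fewer than $n_j$ points, and each has error variance at most $C(2^{-j}/p)^{2\nu}\le C/(n_jp)$. By (F4),
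\begin{equation}\label{up}
T(u\K)\le CH(p^D+u/p).
\end{equation}

\emph{Step 3 (Lower bound).} We show that $L\ge cH$. Select design points in stages $j=0,1,\dots$. At stage $j$, add points in each heavy cube of level $j$ until it contains exactly $\lceil n_j\rceil$ selected points. By induction, after stage $j$ no cube of level $j$ contains more than $\lceil n_j\rceil$ selected points.

Each heavy cube of level $j$ receives at least $n_j/4$ new points. This is clear for $j=0$. For $j\ge1$ we have $n_j\ge2n_{j-1}$, so
\[
\lceil n_j\rceil-\lceil n_{j-1}\rceil\ge\max(1,n_j/2-1)\ge n_j/4 .
\]

List the selected points as $x_1,x_2,\dots$ in order of selection. By (F2) and the chain rule for determinants, $L\ge\sum_i\log(1+v_i/\sigma^2)$, where
\[
v_i=\sup_{g\ne0}\frac{g(x_i)^2}{\|g\|_{\nu,a}^2+\sigma^{-2}\sum_{k<i}g(x_k)^2}
\]
is the variance of $W(x_i)$ given noisy observations at the earlier points.

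Suppose that $x_i$ was selected at stage $j$. Take for $g$ a fixed smooth bump with values in $[0,1]$, rescaled to have support in $\bB(x_i,2^{-j}/a)$ and to equal one at $x_i$. By \eqref{sob} with $t=2^ja$, we have $\|g\|^2_{\nu,a}\le Cn_j$. The support meets boundedly many cubes of level $j$, so it contains at most $Cn_j$ earlier points. Thus $v_i\ge c/n_j$, and each heavy cube contributes at least $c$ to the sum. This proves $L\ge cH\ge cN$.

\emph{Step 4 (Conclusion).} By (F1), \eqref{up} and Step 3,
\[
uT-u^2T_2\le C_1L(p^D+u/p).
\]
Take an integer $p\ge4C_1$, and then $u\ge\max(1,4C_1p^D)$. We get $T\le L/2+uT_2$. Hence $L\le2(L-T)+2uT_2\le(2+4u)(L-T)$. \qed

\subsection{Proof of Lemma \ref{Lapp}}

\emph{Step 1 (A window around $\M$).} We construct a function $w$ with spectrum in $\bB(0,Ca)$ such that
\begin{equation}\label{win}
\|w\|_\infty\le C,\qquad\|w\|_{L_2(\R^D)}^2\le Ca^{d-D},\qquad\sup_\M|1-w|\le Ca^{-s-1}.
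\end{equation}
Consider one of the graphs $\Gamma$ in (M1). Let $\chi\in C_c^\infty(\R^d)$ equal one for $|u|\le2$. Let $\zeta$ be a real Schwartz function on $\R^{D-d}$ with $\zeta(0)=1$ and spectrum in the ball of radius $(1+\|\phi'\|_\infty)^{-1}$. If $d=D$, take $\zeta=1$. Set
\[
U(u,v)=\chi(u)\,\zeta(a(v-\phi(u))),\qquad w_\Gamma=\psi_a*U .
\]
Then $w_\Gamma$ has spectrum in $\bB(0,2a)$ and satisfies the first two bounds in \eqref{win}.

For $x_0=(u_0,\phi(u_0))\in\Gamma$, let
\[
U_0(u,v)=\zeta\big(a(v-\phi(u_0)-\phi'(u_0)(u-u_0))\big).
\]
This is a superposition of plane waves with frequencies in $\bB(0,a)$, so $\psi_a*U_0(x_0)=U_0(x_0)=1$. Moreover $|U-U_0|\le Ca|u-u_0|^{1+\alpha}$ everywhere. It follows that $|w_\Gamma(x_0)-1|\le Ca^{-\alpha}$.

Now take an integer $m\ge(s+1)/\alpha$ and set $w=1-\prod_\Gamma(1-w_\Gamma)^m$. This is a fixed polynomial in the $w_\Gamma$ without constant term, so it has all the required properties.

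\emph{Step 2 (The approximant).} Let $b=a\sqrt{s\log a}$, which exceeds $a$ for large $a$. Put $h=w\cdot(\psi_b*f_0)$. On $\M$ we have $|h-f_0|\le Cb^{-s}+Ca^{-s-1}\le Cb^{-s}$.

A function $g$ with spectrum in $\bB(0,t)$ satisfies $\|g\|_a^2\le Ca^De^{t^2/(4a^2)}\|g\|_{L_2(\R^D)}^2$. Apply this to $w\cdot(\psi_a*f_0)$ with $t=Ca$, and to $w\cdot((\psi_b-\psi_a)*f_0)$ with $t=Ca+2b$. Since $\|(\psi_b-\psi_a)*f_0\|_\infty\le Ca^{-s}$, we obtain
\[
\|h\|_a^2\le Ca^d\big(1+a^{-2s}e^{2b^2/a^2}\big)=2Ca^d,
\]
as claimed. \qed

\subsection{Proof of Lemma \ref{Lrank}}

Let $\ell=\sqrt{\log n}/\bar a$. Partition $\M$ into at most $C\ell^{-d}$ Borel pieces of diameter at most $\ell$, each contained in one of the graphs. On a piece with base point $x_0$, write $x-x_0=p+q$, where $p$ is tangent and $q$ is normal to the graph at $x_0$. Then $|p|\le\ell$ and $|q|\le C\ell^{1+\alpha}$. For $a\le\bar a$ and large $n$, this gives
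\[
a^2|p|^2\le\log n,\qquad4a^2|q|^2\le n^{-\eta\alpha}.
\]
Under $\mu_a$, the variables $\langle\xi,p\rangle$ and $\langle\xi,q\rangle$ are independent and normal. The formula for Gaussian moments gives
\[
\|e^{i\langle\xi,p\rangle}-e_m(\langle\xi,p\rangle)\|_{L_2(\mu_a)}^2\le\frac{(4a^2|p|^2)^m}{m!},
\]
and likewise for $q$. For $p$, take $m=\lceil30\log n\rceil$. The bound is then at most $(4e\log n/m)^m\le n^{-30}$. For $q$, the constant order $m'=\lceil30/(\eta\alpha)\rceil$ gives the same bound.

On this piece, define
\[
W'(x)=\mathcal W\big(e^{i\langle\xi,x_0\rangle}\,e_m(\langle\xi,p\rangle)\,e_{m'}(\langle\xi,q\rangle)\big).
\]
By independence and the triangle inequality, $E(W(x)-W'(x))^2\le9n^{-30}\le n^{-4}$.

Let $V$ consist of the functions that are, on each piece, polynomials of degree less than $m$ in $p$ and less than $m'$ in $q$. Then $W'\in V$, and
\[
\dim V\le C\ell^{-d}m^d\le C(\bar a\sqrt{\log n})^d .
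\]
For $u\le1$, (F4) gives $T(u\K_a)\le\dim V+1$. We also have $T(u\K_a)\le un/\sigma^2$. Splitting the integral in (F1) at $u=1/n$ yields $L(a)\le\sigma^{-2}+(\dim V+1)\log n$. \qed

\subsection{Proof of Lemma \ref{Lmat}}

For $\ell\le1$, partition $\M$ into at most $C\ell^{-d}$ sets of diameter at most $\ell$. By \eqref{loc} and (F4),
\[
T(u\K_{\nu',a})\le C(\ell^{-d}+y\ell^{2\nu}),\qquad y=una^{2\nu}.
\]
If $y\ge1$, the choice $\ell=y^{-1/(2\nu+d)}$ gives $T(u\K_{\nu',a})\le Cy^{d/(2\nu+d)}$. If $y<1$, the same bound follows from $T(u\K_{\nu',a})\le un/\sigma^2\le y/\sigma^2$. Integrating as in (F1) proves the first part.

For the second part, let $t_j=2^ja$ for $0\le j\le J$, where $b\le t_J<2b$. Put $g_0=\psi_a*f_0$, and $g_j=(\psi_{t_j}-\psi_{t_{j-1}})*f_0$ for $j\ge1$. Since $g_j=\psi_{2t_j}*g_j$, we have $\|\partial^kg_j\|_\infty\le C\beta_jt_j^{|k|}$, where $\beta_0=1$ and $\beta_j=t_j^{-s}$ for $j\ge1$.

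Mollify the indicator of the $1/t_j$-neighbourhood of $\M$ at scale $1/t_j$. This gives a function $\chi_j$ that equals one on $\M$ and satisfies $\|\partial^k\chi_j\|_\infty\le Ct_j^{|k|}$. By (M2), its support has volume at most $Ct_j^{d-D}$.

The function $h=\sum_j\chi_jg_j$ equals $\psi_{t_J}*f_0$ on $\M$, which gives the error bound. By \eqref{sob},
\[
\|\chi_jg_j\|^2_{\nu,a}\le C\beta_j^2a^{-2\nu}t_j^{2\nu+d}.
\]
Since $2\nu+d-2s\ge d>0$, these bounds grow geometrically for $j\ge1$. The triangle inequality gives $\|h\|^2_{\nu,a}\le C(a^d+a^{-2\nu}b^{2\nu+d-2s})=C(a^d+nb^{-2s})$. \qed

\subsection{Proof of Lemma \ref{Lnorm}}

Choose a set $\mathcal N\subset\M$ with $|\mathcal N|\le n^C$, and a Borel map $q:\M\to\mathcal N$ with $|x-q(x)|\le1/(n\bar a)$. Let $A_\theta=(K_\theta(x,y))_{x,y\in\mathcal N}$, and let $\varphi_\theta(x)$ be the column of $A_\theta^{1/2}$ indexed by $q(x)$. Every $g$ in the RKHS satisfies $|g-g\circ q|^2\le2\|g\|_\theta^2/n$ on $\M$. Moreover $g\circ q=\langle w,\varphi_\theta\rangle$ for a vector $w$ with $|w|\le\|g\|_\theta$.

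As in the proof of Lemma \ref{Lml}, there are at most $n^C$ representatives $\theta'$ such that each $\theta$ has one with $\|A_\theta-A_{\theta'}\|\le1/n$. Since $\|A_\theta^{1/2}-A_{\theta'}^{1/2}\|\le\|A_\theta-A_{\theta'}\|^{1/2}$, we get
\begin{equation}\label{disc}
\sup_\M|g-\langle w,\varphi_{\theta'}\rangle|\le3\|g\|_\theta/\sqrt n .
\end{equation}

Fix a representative, write $\varphi=\varphi_{\theta'}$, and let $\Sigma=I+n\int\varphi\varphi^T\,dG$. Put $r=n^{-1/d+\eta}$. If $|x-y|\le r$, then $|\varphi(x)-\varphi(y)|^2\le2n^{-\eta}+4/n$. Averaging over $y\in\bB(x,r)$ and using (G), we obtain
\[
\langle w,\varphi(x)\rangle^2\le Cn^{-\eta'}w^T\Sigma w\quad\text{for all }w,\qquad\eta'=\min(\eta,\eta d,1).
\]
Consequently the independent positive semidefinite matrices
\[
\Sigma^{-1/2}\big(\varphi(X_i)\varphi(X_i)^T+I/n\big)\Sigma^{-1/2}
\]
have norm at most $\beta=Cn^{-\eta'}$, and their means sum to $I$. Under these conditions the matrix Chernoff inequality \cite[Theorem 1.1]{Tropp} states that their sum is $\succeq I/2$, except with probability at most $|\mathcal N|e^{-1/(8\beta)}$. On that event,
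\[
\|\langle w,\varphi\rangle\|_2^2\le2\|\langle w,\varphi\rangle\|_n^2+2|w|^2/n\quad\text{for all }w .
\]
A union bound over the representatives, together with \eqref{disc}, completes the proof. \qed

\bigskip\centerline{\Large\bf Appendix}

\section{Proofs of the Main Results}

\subsection{Proofs of Theorems \ref{T1} and \ref{T4} under fixed design}

Let $\theta$ denote the scalar hyperparameter, and let $\epsilon_n$ be the rate in the theorem under consideration. Take $\Psi=Cn\epsilon_n^2$ with $C$ large. We verify three properties, for every design in $\M$.
\begin{itemize}
\item[(P1)] $\rho(\kappa\le\Psi)\ge e^{-\Psi}$.
\item[(P2)] $T(\theta)\le C(\kappa(\theta)+\Psi)$ for all $\theta$.
\item[(P3)] There are $\theta_*$ and $h$, not depending on the design, with $\sup_\M|h-f_0|\le C\epsilon_n$ and $\|h\|_{\theta_*}^2\le\Psi$.
\end{itemize}

\emph{Squared exponential prior.} Put $b_n=(n/\log n)^{1/(2s+d)}$ and $a_n=b_n/\sqrt{\log n}$. Then $\epsilon_n=b_n^{-s}$ and $n\epsilon_n^2=b_n^d\log n$. For $a\in[a_n,2a_n]$, Lemmas \ref{Lapp} and \ref{Lrank} give (P3) and
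\[
\kappa(a)\le L(a)+B(a)\le C(b_n^d\log n+nb_n^{-2s}+a_n^d)\le\Psi .
\]
By \eqref{tail}, this interval has prior mass at least $\exp(-Cb_n^d\log n)$, which proves (P1). Lemma \ref{Lse} gives $T\le L\le C\kappa$, which proves (P2).

\emph{Mat\'ern priors.} Put $b_n=n^{1/(2s+d)}$, so that $n\epsilon_n^2=b_n^d=nb_n^{-2s}$.

Under (H1), take $a\in[b_n^{1-s/\nu},2b_n^{1-s/\nu}]$. Under (H2) with $s<1/2$, do the same with $\nu=1/2$. Under (H2) with $s\ge1/2$, take $a=1$ and $\nu\in[s,s+1/\log n]$. In each case this set of hyperparameters has prior mass at least $n^{-C}$. On it, the number $b$ of Lemma \ref{Lmat} satisfies $a\le b\asymp b_n$. That lemma therefore gives (P1) and (P3).

Under (H1), (P2) follows from Lemma \ref{Lma}. Under (H2), it follows from Lemma \ref{Lma} when $\nu\le s+1$. When $\nu>s+1$ we have $a=1$, and the first part of Lemma \ref{Lmat}, applied at regularity $s+1$, gives $T\le L\le Cn^{d/(2s+2+d)}\le\Psi$.

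\emph{Conclusion.} Conditioning on $\theta$ gives
\[
n\int\|f-f_0\|_n^2\,d\Pi(f\mid S_n)=\int\big\{n\|\hat f_\theta-f_0\|_n^2+\sigma^2T(\theta)\big\}\,d\rho(\theta\mid S_n).
\]
By (P1), Lemma \ref{Lml} applies. By \eqref{ml2} and (P2), the integrand is at most $C\Psi$ on $\{\kappa\le C\Psi\}$. The complement has posterior mass at most $n^{-3}$, and there the integrand is at most $Cn$. This proves the fixed design bounds.

For the plug-in posterior, $\Lambda_{\hat a}\ge\frac12\int\Lambda_a\,d\rho(a)\ge\frac12e^{-C\Psi}$. Hence \eqref{ml1} gives $\kappa(\hat a)\le C\Psi$, and the same bound on the integrand applies. \qed

\subsection{Proofs of Theorems \ref{T2} and \ref{T4} under random design}

The conclusions of the previous subsection hold conditionally on any design, and hence unconditionally.

\emph{Part 1.} Let $\ell_f=(f-f_0)^2\wedge1$ and $\Delta(f)=\frac n2\int\ell_f\,dG-\sum_i\ell_f(X_i)$. Since $e^{-u}\le1-u/2$ on $[0,1]$, we have $Ee^{\Delta(f)}\le1$. The likelihood ratio $\Lambda_f$ of $f$ to $f_0$ has mean one given the design. By Fubini's theorem and Markov's inequality, $\int\Lambda_fe^{\Delta(f)}\,d\Pi(f)\le n$ with probability at least $1-1/n$.

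Divide by $\int\Lambda_f\,d\Pi(f)$, which is at least $e^{-C\Psi}$ by \eqref{ml3}. Jensen's inequality then gives $\int\Delta(f)\,d\Pi(f\mid S_n)\le C\Psi$. Since $\sum_i\ell_f(X_i)\le n\|f-f_0\|_n^2$, the fixed design bound proves Part 1.

\emph{Part 2.} We first record a consequence of (G). For small $r$, a maximal $3r$-separated set $\{x_1,\dots,x_N\}\subset\M$ has $N\asymp r^{-d}$. Suppose that $nr^d$ is at least a positive power of $n$. By Chernoff's bound, with probability at least $1-C/n$, for all $k$,
\begin{equation}\label{counts}
cnr^d\le\#\{i:X_i\in\bB(x_k,r/2)\}\le\#\{i:X_i\in\bB(x_k,r)\}\le Cnr^d .
\end{equation}

Let $v_\theta(x)\le1$ be the posterior variance of $f(x)$ given $\theta$. The quantity to be bounded is
\[
\int\Big\{\|\hat f_\theta-f_0\|_2^2+\int v_\theta\,dG\Big\}\,d\rho(\theta\mid S_n).
\]
For a standard normal $Z$, any real $m$ and any $v\le1$,
\[
E[(m+\sqrt vZ)^2\wedge1]\ge E[vZ^2\wedge1]\ge vE[Z^2\wedge1].
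\]
Hence Part 1 bounds the variance term by $C\epsilon_n^2$.

For the other term, choose $\eta>0$ with $1-2\eta d>d/(2s+d)$, and let $\bar a=n^{1/d-2\eta}$. By \eqref{counts} with $r=1/\bar a$, the design contains $c\bar a^d$ points that are $1/\bar a$-separated. If the inverse bandwidth exceeds $\bar a$, Lemma \ref{Lse} or Lemma \ref{Lma} gives $\kappa\ge c\bar a^d\gg\Psi$. So the inverse bandwidth is at most $\bar a$ on $\{\kappa\le C\Psi\}$.

The kernels $(K_\theta+K_{\theta_*})/2$, for $\theta$ with inverse bandwidth at most $\bar a$, satisfy the conditions of Lemma \ref{Lnorm}. Let $\kappa(\theta)\le C\Psi$, and put $g=\hat f_\theta-h$ with $h$ from (P3). By \eqref{ml2}, (P2) and (P3), we have $\|g\|_n^2\le C\epsilon_n^2$. The squared norm of $g$ in the RKHS of the averaged kernel is at most $2\|\hat f_\theta\|_\theta^2+2\|h\|_{\theta_*}^2\le C\Psi$. Lemma \ref{Lnorm} now gives $\|\hat f_\theta-f_0\|_2^2\le C\epsilon_n^2$.

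The remaining values of $\theta$ have posterior mass at most $n^{-3}$. They satisfy $\|\hat f_\theta\|_\infty^2\le\|\hat f_\theta\|_\theta^2\le Cn$, so they contribute at most $Cn^{-2}$. \qed

\subsection{Proof of Theorem \ref{T3}}

Let $b_n=(n/\log n)^{1/(2s+d)}$ and $a_n=b_n/\sqrt{\log n}$. We show that, for every small $f_0$, the posterior lies close to one linear space of dimension $O(b_n^d)$. We then choose $f_0$ far from that space.

\emph{Step 1 (The posterior avoids large determinants).} Suppose that $\|f_0\|_\infty\le\epsilon_n$. Taking $h=0$ shows that $B(a)\le n\epsilon_n^2/\sigma^2$ for every $a$. By Lemma \ref{Lrank}, $L(a)\le Cn\epsilon_n^2$ for $a\le a_n$. For large $n$ we have $\rho((0,a_n])\ge1/2$, whatever $\rho$ is. Thus Lemma \ref{Lml} applies with $\Psi=Cn\epsilon_n^2$. Together with Lemma \ref{Lse}, it gives, with probability at least $1-C/n$,
\begin{equation}\label{low1}
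\rho(L(a)>C_0n\epsilon_n^2\mid S_n)\le n^{-3},
\end{equation}
where $C_0$ does not depend on $f_0$.

\emph{Step 2 (Large $a$ gives a large determinant).} Let $\bar a=Ma_n$ and $r=1/(\lambda Mb_n)$, where the constants $\lambda$ and $M$ are chosen below. Put $\tau=s/(2s+d)$ and $m=\lceil n^\tau\rceil$. On the event \eqref{counts}, each ball $\bB(x_k,r/2)$ contains at least $m$ design points. Hence the design contains $m$ disjoint groups, each consisting of $N\ge cr^{-d}$ points that are $r$-separated.

We bound the smallest eigenvalue on a group by the Fourier method of Narcowich and Ward \cite{NW}. Let $F$ be a smooth even probability density supported in $\bB(0,1)$, with characteristic function $\varphi$. Let $t=C_1/r$. If $C_1$ is large enough, depending only on $D$, then the matrix $(\varphi(t(x-y)))$ on an $r$-separated set has off-diagonal absolute row sums at most $1/2$. It is therefore $\succeq I/2$.

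For large $n$ we have $t\ge\bar a$, and so
\[
t^{-D}F(\xi/t)\le Ce^{t^2/(4\bar a^2)}\mu_{\bar a}(\xi)=Cn^{C_1^2\lambda^2/4}\mu_{\bar a}(\xi).
\]
Choose $\lambda$ so that $C_1^2\lambda^2/4=\tau/2$. The matrix of $K_{\bar a}$ on each group is then $\succeq cn^{-\tau/2}I$. The same holds for every $a\ge\bar a$ by the Schur product theorem, because $K_a/K_{\bar a}$ is a positive semidefinite kernel with unit diagonal.

Let $\K_{ll}$ be the block of $\K_a$ belonging to the $l$th group. The decomposition in (F3) and the concavity of $\log\det$ give, for all $a\ge\bar a$,
\[
L(a)\ge\frac1m\sum_{l=1}^mL(m\K_{ll})\ge N\log(1+cn^{\tau/2})\ge cM^dn\epsilon_n^2 .
\]
For large $n$, the last constant does not depend on $M$. Fix $M$ with $cM^d>C_0$. Then \eqref{low1} gives $\rho(a>\bar a\mid S_n)\le n^{-3}$.

\emph{Step 3 (The posterior is close to a linear space).} Let $V$ be the space of Lemma \ref{Lrank} for this $\bar a$. It is nonrandom, and $\dim V\le Cb_n^d$. Let $Q$ be either $G$ or the empirical measure of the design, and let $\delta_Q(f)$ be the distance from $f$ to $V$ in $L_2(Q)$. Then $\delta_Q^2$ is a nonnegative quadratic form, and its mean under $GP(0,K_a)$ is at most $n^{-4}$ for $a\le\bar a$.

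Given $a$, the posterior second moment kernel of $f$ is $\preceq(1+\|\hat f_a\|_a^2)K_a$. By \eqref{ml2}, this is $\preceq CnK_a$. The conditional posterior mean of $\delta_Q(f)^2$ is therefore at most $Cn^{-3}$ for $a\le\bar a$, and at most $Cn$ for all $a$. Consequently, with probability at least $1-C/n$,
\begin{equation}\label{low2}
\delta_Q(\hat f)^2\le\int\delta_Q(f)^2\,d\Pi(f\mid S_n)\le Cn^{-2}.
\end{equation}

\emph{Step 4 (Choice of the truth).} Now take $r=1/(M'b_n)$ with $M'\ge1$, and let the $x_k$ be the centers in \eqref{counts} for this radius. Let $g$ be a smooth function with values in $[0,1]$, equal to one on $\bB(0,1/2)$ and supported in $\bB(0,1)$. Put $g_k=g((\cdot-x_k)/r)$. For independent uniform signs $\omega_k$, define
\[
g_\omega=\sum_k\omega_kg_k,\qquad f_\omega=c_0r^sg_\omega .
\]
If $c_0$ is small, then $f_\omega\in\F_s(R)$ and $\|f_\omega\|_\infty\le\epsilon_n$ for all $\omega$.

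Work in $L_2(Q)$, on the event \eqref{counts}. The $g_k$ are orthogonal, and their squared norms are of order $r^d$. Hence $\|g_\omega\|^2\ge c_1$, with $c_1>0$ independent of $M'$. Let $P$ be the orthogonal projection onto $V$. Bessel's inequality gives
\begin{align*}
E_\omega\|Pg_\omega\|^2&=\sum_k\|Pg_k\|^2\le Cr^d\dim V\le C(M')^{-d},\\
\operatorname{Var}_\omega\|Pg_\omega\|^2&\le2\sum_{k,l}\langle Pg_k,g_l\rangle^2\le Cr^{2d}\dim V\to0 .
\end{align*}
Fix $M'$ so that the first bound is at most $c_1/4$. By Chebyshev's inequality, $\delta_Q(f_\omega)\ge c\epsilon_n$ for both choices of $Q$, with probability tending to one jointly over $\omega$ and the design. By Fubini's theorem, there is a nonrandom sequence $\omega_n$ for which this holds with probability tending to one over the design.

Take $f_n=f_{\omega_n}$. Since $\|f-f_n\|_{L_2(Q)}\ge\delta_Q(f_n)-\delta_Q(f)$, both assertions follow from \eqref{low2} and Markov's inequality. \qed

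\begin{thebibliography}{99}

\bibitem{BPY} Bhattacharya, A., Pati, D. and Yang, Y. (2019). Bayesian fractional posteriors. \emph{Ann. Statist.} 47, 39--66.

\bibitem{BS} Birman, M. Sh. and Solomyak, M. Z. (1967). Piecewise-polynomial approximations of functions of the classes $W_p^\alpha$. \emph{Mat. Sb.} 73, 331--355.

\bibitem{CKP} Castillo, I., Kerkyacharian, G. and Picard, D. (2014). Thomas Bayes' walk on manifolds. \emph{Probab. Theory Related Fields} 158, 665--710.

\bibitem{FB} Fang, X. and Bhadra, A. (2023). Posterior concentration for Gaussian process priors under rescaled and hierarchical Mat\'ern and confluent hypergeometric covariance functions. arXiv:2312.07502.

\bibitem{HS} Hamm, T. and Steinwart, I. (2021). Adaptive learning rates for support vector machines working on data with low intrinsic dimension. \emph{Ann. Statist.} 49, 3153--3180.

\bibitem{LM} Laurent, B. and Massart, P. (2000). Adaptive estimation of a quadratic functional by model selection. \emph{Ann. Statist.} 28, 1302--1338.

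\bibitem{LSY} Lei, G., Shi, L. and Yuan, X. (2026). High-order Gaussian approximation of Besov functions on manifolds. arXiv:2610.27022.

\bibitem{NW} Narcowich, F. J. and Ward, J. D. (1991). Norms of inverses and condition numbers for matrices associated with scattered data. \emph{J. Approx. Theory} 64, 69--94.

\bibitem{Rosa} Rosa, P. (2025). $L^2$-posterior contraction rates for Gaussian process and random series priors in Bayesian nonparametric regression models. arXiv:2512.20503.

\bibitem{RBTR} Rosa, P., Borovitskiy, V., Terenin, A. and Rousseau, J. (2023). Posterior contraction rates for Mat\'ern Gaussian processes on Riemannian manifolds. arXiv:2309.10918.

\bibitem{SV} Sniekers, S. and van der Vaart, A. (2015). Adaptive Bayesian credible sets in regression with a Gaussian process prior. arXiv:1504.07972.

\bibitem{Stone} Stone, C. J. (1982). Optimal global rates of convergence for nonparametric regression. \emph{Ann. Statist.} 10, 1040--1053.

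\bibitem{SHV} Szab\'o, B., Hadji, A. and van der Vaart, A. (2023). Adaptation using spatially distributed Gaussian processes. arXiv:2312.14130.

\bibitem{SVZ} Szab\'o, B., van der Vaart, A. W. and van Zanten, J. H. (2013). Empirical Bayes scaling of Gaussian priors in the white noise model. \emph{Electron. J. Stat.} 7, 991--1018.

\bibitem{TWCD} Tang, T., Wu, N., Cheng, X. and Dunson, D. (2024, revised 2026). Adaptive Bayesian regression on data with low intrinsic dimensionality. arXiv:2407.09286.

\bibitem{Tropp} Tropp, J. A. (2012). User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.} 12, 389--434.

\bibitem{VZ} van der Vaart, A. W. and van Zanten, J. H. (2009). Adaptive Bayesian estimation using a Gaussian random field with inverse Gamma bandwidth. \emph{Ann. Statist.} 37, 2655--2675.

\bibitem{YD} Yang, Y. and Dunson, D. B. (2016). Bayesian manifold regression. \emph{Ann. Statist.} 44, 876--905. Numbering as in arXiv:1305.0617.

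\end{thebibliography}
\end{document}
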